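# Global uniqueness of Poiseuille flows with arbitrary flux in generic periodic pipes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the steady Navier–Stokes system in a straight three dimensional periodic pipe with no-slip wall. For any prescribed flux and period, and for a generic cross-section, we prove that the Poiseuille flow is the only solution. No smallness, symmetry or sign condition is imposed on the solutions, and there is no external force. For a generic cross-section and a given period, at most countably many fluxes are exceptional. Global uniqueness also persists under small forces for an open and dense set of cross-sections. The main step is a boundary layer analysis of rapidly oscillating deformations of the wall, which shows that a non-parallel steady flow cannot survive all small changes of the cross-section.

## 1. Introduction and Main Results

Let $\Sigma\subset\mathbb R^2$ be a bounded connected smooth domain with coordinates $(y,z)$, and let $\Omega=\mathbb T_{2\pi L}\times\Sigma$ be the pipe with period $2\pi L$ in the axial variable $x$. We consider

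$$-\Delta \boldsymbol u+\boldsymbol u\cdot\nabla \boldsymbol u+\nabla p=\boldsymbol F,\qquad \operatorname{div}\boldsymbol u=0\quad\text{in }\Omega, \tag{1.1}$$

$$\boldsymbol u=0\ \text{ on }\partial\Omega,\qquad \int_\Sigma u_1\,dy\,dz=\Phi . \tag{1.2}$$

A solution means a weak solution with $\boldsymbol u\in H^1(\Omega)$. The pressure has the form $p=\tilde p-Gx$, where $\tilde p$ is periodic and $G\in\mathbb R$ is unknown. For $\boldsymbol F=0$ one solution is the Poiseuille flow $\boldsymbol U=U(y,z)\boldsymbol e_1$, determined by

$$-\Delta U=G\ \text{ in }\Sigma,\qquad U=0\ \text{ on }\partial\Sigma,\qquad \int_\Sigma U=\Phi .$$

Whether it is the only solution is a basic question behind Leray's problem on flows through distorted pipes [8]. Amick [2] solved that problem for small flux. Ladyzhenskaya and Solonnikov [12] constructed solutions for every flux, but identifying their far fields requires a uniqueness theorem in the straight pipe. The energy method gives such a theorem only for small flux.

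For large flux, all the uniqueness results we know restrict the class of solutions. Rabier [14] studied the linearized problem in a two dimensional strip. Sha, Wang and Xie [16] proved uniform structural stability in a strip of short period, and uniqueness among flows with small transverse velocity. They pointed to the removal of this smallness as the remaining step towards global uniqueness. Large fluxes with arbitrary period were treated in [17]. Galdi, Gazzola, Korobkov, Ren and Sperone [9], extending an idea of McLeod, obtained local uniqueness in the infinite strip for every flux, and global uniqueness in a symmetric subclass.

In the circular pipe, Wang and Xie [19] proved structural stability for axisymmetric perturbations. Recently Sha, Wang and Xie [18] showed that bounded axisymmetric flows with nonnegative axial velocity are Hagen–Poiseuille flows. They also note that global uniqueness in three dimensional pipes is largely open.

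Here we remove every restriction on the periodic solution, and assume instead that the cross-section is generic. Fix any bounded connected smooth domain $\Sigma_0$, and let $\mathcal E^\infty$ be the space of smooth embeddings $T:\overline{\Sigma_0}\to\mathbb R^2$ with the $C^\infty$ topology. A property holds *for generic $\Sigma$* if it holds for $\Sigma=T(\Sigma_0)$ whenever $T$ lies outside a meagre subset of $\mathcal E^\infty$.

**Theorem 1.1.** *Let $\boldsymbol F=0$.*

*(a) Let $L>0$ and $\Phi\in\mathbb R$ be arbitrary. For generic $\Sigma$, the Poiseuille flow is the only solution of (1.1)–(1.2).*

*(b) Let $L>0$. For generic $\Sigma$, the Poiseuille flow is the only solution for all but countably many fluxes. Likewise, given $\Phi$, for generic $\Sigma$ it is the only solution for all but countably many periods.*

*(c) For generic $\Sigma$, the Poiseuille flow is the only solution for almost every $(L,\Phi)\in(0,\infty)\times\mathbb R$.*

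**Remark 1.1.** The admissible cross-sections include strictly convex domains arbitrarily $C^\infty$-close to a disc. They also include multiply connected domains.

**Remark 1.2.** Travelling waves in pipes have been computed at large Reynolds number [6, 20]. The theorem does not exclude them. It says that, generically, no non-parallel travelling wave has speed zero.

The second result is a structural stability theorem in which uniqueness holds among all solutions.

**Theorem 1.2.** *Let $L>0$ and $\Phi\in\mathbb R$. There is an open dense set $\mathcal U\subset\mathcal E^\infty$ with the following property. For each $T\in\mathcal U$ there are $\varepsilon,C>0$ such that, if $\Sigma=T(\Sigma_0)$ and $\|\boldsymbol F\|_{L^2(\Omega)}\le\varepsilon$, then (1.1)–(1.2) has exactly one solution, and*

$$\|\boldsymbol u-\boldsymbol U\|_{H^2(\Omega)}\le C\|\boldsymbol F\|_{L^2(\Omega)} .$$

**Remark 1.3.** These theorems do not decide uniqueness for a particular cross-section such as the disc. They do not cover the two dimensional strip, whose shape cannot be varied. They say nothing about non-periodic solutions, so they do not solve Leray's problem. Unlike those in [16], the constants in Theorem 1.2 may depend on the flux.

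We now describe the method. A non-parallel solution belongs to a circle of translates, so its linearization has a cokernel, and one expects it to disappear under a generic translation invariant perturbation. This principle is familiar for equivariant equations [5] and for frozen waves of scalar parabolic equations [4, 11]. Generic finiteness of steady Navier–Stokes flows goes back to Foias and Temam [7]; see also [15].

The difficulty here is that only $x$-independent perturbations of the wall are allowed. Hadamard's formula then shows only that the product of two wall shears, of the solution and of an adjoint solution, has zero *axial mean*. We differentiate this identity repeatedly along rapidly oscillating deformations, following the idea of Henry's method of rapidly oscillating solutions [10]. The viscous terms of the resulting boundary layers separate the axial Fourier modes. The inertial terms show that every mode is present in the solution, and that every mode of the adjoint solution vanishes on a piece of the wall. This contradicts unique continuation.

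In Section 2, Theorem 1.1 is reduced to the nonexistence of an analytic family of non-parallel flows. Section 3 contains the boundary layer analysis, and Section 4 rules out such a family. Theorem 1.2 is proved in Section 5. Two elementary lemmas are given in the appendix.

## 2. Formulation and reduction to an analytic family

Throughout Sections 2–4 we take $\boldsymbol F=0$. We write $\langle f\rangle$ for the mean in $x$, and $\hat f_n=\langle fe^{-inx/L}\rangle$.

### 2.1. Weak formulation

Let $\mathcal E$ be the set of $C^1$ embeddings of $\overline{\Sigma_0}$. It is open in the separable Banach space $C^1(\overline{\Sigma_0};\mathbb R^2)$. For $T\in\mathcal E$, we identify functions on $\Omega=\mathbb T_{2\pi L}\times T(\Sigma_0)$ with their pullbacks to the fixed pipe $\mathbb T_{2\pi}\times\Sigma_0$. Set

$$X=(H_0^1)^3\times(L^2/\mathbb R)\times\mathbb R .$$

For $Z=(\boldsymbol u,\tilde p,G)$ and $Z^*=(\boldsymbol\phi,\tilde\varpi,G^*)$ in $X$, define

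$$\mathcal F(Z)[Z^*]=\int_\Omega\Big(\nabla\boldsymbol u:\nabla\boldsymbol\phi+(\boldsymbol u\cdot\nabla\boldsymbol u)\cdot\boldsymbol\phi-\tilde p\operatorname{div}\boldsymbol\phi-\tilde\varpi\operatorname{div}\boldsymbol u-G\phi_1-G^*u_1\Big)+2\pi L\Phi G^* .$$

Then (1.1)–(1.2) reads $\mathcal F(Z)=0$ in $X'$, and $\mathcal F$ is real analytic in $(Z,T,L,\Phi)$. The Stokes part of $D_Z\mathcal F$ is an isomorphism and the rest is compact, so $D_Z\mathcal F$ is Fredholm of index zero.

Put $\varpi=\tilde\varpi-G^*x$ and $E(\boldsymbol\phi)=\nabla\boldsymbol\phi+\nabla\boldsymbol\phi^{T}$. At a solution, the adjoint equation $D_Z\mathcal F(Z)^*Z^*=0$ is

$$-\Delta\boldsymbol\phi+\nabla\varpi=E(\boldsymbol\phi)\boldsymbol u,\qquad \operatorname{div}\boldsymbol\phi=0,\qquad \boldsymbol\phi|_{\partial\Omega}=0,\qquad\int_\Sigma\phi_1=0. \tag{2.1}$$

Every solution satisfies the energy identity

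$$\int_\Omega|\nabla\boldsymbol u|^2=2\pi L\,G\,\Phi . \tag{2.2}$$

If $\boldsymbol u$ is independent of $x$, the energy identity for $(u_2,u_3)$ gives $u_2=u_3=0$, and hence $\boldsymbol u=\boldsymbol U$.

Call $\boldsymbol u$ *primitive* if $\{n:\hat{\boldsymbol u}_n\neq0\}$ generates $\mathbb Z$. This is an open condition. Any solution other than $\boldsymbol U$ is primitive once $L$ is replaced by $L/d$ for a suitable integer $d\geq1$. A primitive solution is not isolated, since its translates are solutions. Therefore $D_Z\mathcal F$ is not invertible there, and (2.1) has a solution $Z^*\neq0$.

We use two standard results on the Dirichlet problem for the Stokes system with lower order terms, which is elliptic in the sense of Agmon, Douglis and Nirenberg.

* On a smooth domain, solutions are smooth. The linearized problems are Fredholm in every Sobolev space $H^m$, with the same smooth kernels and cokernels [1].
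* Solutions of (1.1)–(1.2) and of (2.1) are real analytic in the interior and up to any flat part of the wall [13, Chapter 6].

On a flat part $\{y=0\}$ of the wall, the equations determine all derivatives of $\boldsymbol u$ recursively from

$$\partial_yu_1,\quad\partial_yu_3,\quad\partial_xp,\quad\partial_zp .$$

By analyticity, these four functions on an open piece of the flat wall determine $\boldsymbol u$. The same is true for $\boldsymbol\phi$ when $\boldsymbol u$ is given. We refer to this as *unique continuation*.

### 2.2. Reduction

The heart of the paper is the following statement.

**Proposition 2.1.** *Fix $L$ and $\Phi$. There is no real analytic map $T\mapsto(Z(T),Z^*(T))\in X\times X$ on a ball of $\mathcal E$ such that, for every $T$, $Z(T)$ is a primitive solution and $Z^*(T)$ is a nonzero solution of (2.1).*

A subset of a Banach space is called *thin* if it is contained in a countable union of sets $\{t\in B:g(t)=0\}$, where $B$ is a ball and $g\not\equiv0$ is real analytic on $B$. On product spaces we use product balls.

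*Proof of Theorem 1.1, assuming Proposition 2.1.* Apply Lemma A.1 to the map

$$(Z,Z^*)\mapsto\big(\mathcal F(Z),\,D_Z\mathcal F(Z)^*Z^*\big)$$

on the open set where $\boldsymbol u$ is primitive and $Z^*\neq0$. Its derivative is triangular with Fredholm diagonal entries. As parameter we may take $T$, $(T,\Phi)$, $(T,L)$ or $(T,L,\Phi)$, the remaining quantities being fixed.

In each case, an analytic family would restrict to one forbidden by Proposition 2.1. Hence the parameters admitting a primitive solution form a thin set. Taking the union over the periods $2\pi L/d$, we see that the parameters admitting a solution $\boldsymbol u\ne\boldsymbol U$ form a thin set.

A thin subset of $\mathcal E$ meets $\mathcal E^\infty$ in a meagre set. Indeed, suppose that $g$ vanishes on a nonempty $C^\infty$-open subset of $B$. By analyticity along segments it vanishes at all smooth points of $B$, and so everywhere by density. This proves (a).

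For (b) and (c), let $g(T,t)\not\equiv0$ be one of the countably many functions defining the thin set, where $t$ is $\Phi$, $L$ or $(L,\Phi)$. Choose $t_0$ with $g(\cdot,t_0)\not\equiv0$, and discard the thin set $\{T:g(T,t_0)=0\}$. For the remaining $T$ one has $g(T,\cdot)\not\equiv0$. Its zero set is countable in one variable and has measure zero in two. ∎

## 3. Boundary layer analysis for the shape derivative

In this section and the next we suppose that a family as in Proposition 2.1 exists on a ball $B\subset\mathcal E$.

### 3.1. Wall data and shape derivatives

Along any finite dimensional affine family of smooth maps $T$, the pair $(Z,Z^*)$ is analytic with values in every $H^m$. To see this, perform the Lyapunov–Schmidt reduction at a smooth $T$, using smooth complements. It can be carried out in $H^m$ as well as in $X\times X$, and the two reductions agree by local uniqueness. The family is the reduction map evaluated at finitely many analytic coordinates.

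The ball $B$ contains a smooth map whose image has a straight boundary segment. Indeed, start from any smooth map in $B$, and write a piece of the boundary of its image as $y=\gamma(z)=O(z^2)$. With a cutoff $\chi$ equal to $1$ near the origin, the map

$$(y,z)\mapsto\big(y-\gamma(z)\chi(y/\eta,z/\eta),\,z\big)$$

flattens the boundary near the origin and is $O(\eta)$-close to the identity in $C^1$. After changing $\Sigma_0$ and shrinking $B$, we may therefore assume that $B$ is centred at the identity, and that $\Sigma_0$ coincides with $\{y>0\}$ near a segment $\{0\}\times I$.

For $s\in I$, let

$$\mathcal C_s=\{T\in B:\ T\text{ is smooth and }T-\mathrm{id}\text{ is constant near }(0,s)\}.$$

This set is convex and contains the identity. For $T\in\mathcal C_s$ the wall is flat near $z=s$, and we use the reference coordinates there. Define the wall shears

$$\tau_j=\partial_yu_j|_{y=0},\qquad\sigma_j=\partial_y\phi_j|_{y=0},\qquad j=1,3 .$$

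The equations give

$$\begin{aligned}
u_1&=\tau_1y+\tfrac12\partial_xp\,y^2+O(y^3),\\
u_2&=-\tfrac12(\partial_x\tau_1+\partial_z\tau_3)y^2+O(y^3),\\
u_3&=\tau_3y+\tfrac12\partial_zp\,y^2+O(y^3),
\end{aligned} \tag{3.1}$$

where $p$ is evaluated on the wall. The same formulas hold for $(\boldsymbol\phi,\sigma,\varpi)$.

**Definition 3.1.** A *wall expression* is a real polynomial $P$ in finitely many averages $\langle\theta A\rangle$. Here $\theta(x)$ is a real trigonometric polynomial, and $A$ is a real polynomial in $\tau_j$, $\sigma_j$ and their derivatives in $x$ and $z$. Its value at $z=s$ for $T\in\mathcal C_s$ is denoted by $P(T,s)$. We say that $P$ is *null on an open interval* $J\subset I$ if

$$P(T,s)=0\qquad\text{for all }s\in J\text{ and all }T\in\mathcal C_s .$$

The same term is used for complex expressions and for expressions containing the pressures.

If $P$ is null on $J$, so is $\partial_zP$, because each $T\in\mathcal C_s$ belongs to $\mathcal C_{s'}$ for $s'$ near $s$.

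Fix $T\in\mathcal C_s$ and an interval $J'\ni s$ along which $T$ is a translation. For $h\in C_c^\infty(J')$ put $\boldsymbol V=h(z)\chi(y)\boldsymbol e_2$, where now $\chi$ is a fixed cutoff with small support that equals $1$ near $y=0$. Let a dot denote the derivative of the pulled-back family along $T+t\boldsymbol V$ at $t=0$. The shape derivatives

$$\boldsymbol u'=\dot{\boldsymbol u}-\boldsymbol V\cdot\nabla\boldsymbol u,\qquad \boldsymbol\phi'=\dot{\boldsymbol\phi}-\boldsymbol V\cdot\nabla\boldsymbol\phi$$

are smooth and depend linearly and continuously on $h$. They are divergence free, have zero flux, and satisfy

$$\begin{aligned}
-\Delta\boldsymbol u'+\nabla p'&=\boldsymbol f:=-\boldsymbol u\cdot\nabla\boldsymbol u'-\boldsymbol u'\cdot\nabla\boldsymbol u, &\quad \boldsymbol u'|_{\partial\Omega}&=-h(\tau_1,0,\tau_3),\\
-\Delta\boldsymbol\phi'+\nabla\varpi'&=\boldsymbol g:=E(\boldsymbol\phi')\boldsymbol u+E(\boldsymbol\phi)\boldsymbol u', & \boldsymbol\phi'|_{\partial\Omega}&=-h(\sigma_1,0,\sigma_3).
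\end{aligned} \tag{3.2}$$

The boundary data are zero away from the support of $h$. We write $\tau_j'=\partial_yu_j'|_{y=0}$ and $\sigma_j'=\partial_y\phi_j'|_{y=0}$.

**Lemma 3.1.** *The expression $\langle\tau_1\sigma_1+\tau_3\sigma_3\rangle$ is null on $I$.*

*Proof.* Multiply the first equation of (3.2) by $\boldsymbol\phi$, multiply (2.1) by $\boldsymbol u'$, integrate and subtract. The pressure terms vanish, since both fields have zero flux and are tangent to the wall. What remains is

$$\int h\,\langle\tau_1\sigma_1+\tau_3\sigma_3\rangle\,dz=0,$$

and $h$ is arbitrary. ∎

### 3.2. The boundary layer expansion

We extend (3.2) to complex $h$ by linearity.

**Lemma 3.2.** *Let $h=a(z)e^{iNz}$ with $a\in C_c^\infty(J')$ and $N\to+\infty$. For any $m$ and $M$, the problem (3.2) has an approximate solution with errors $O(N^{-M})$ in $C^m$. Its wall shears vanish outside $\operatorname{supp}a$. On any open set where $a=1$, they have expansions in powers of $N^{-1}$, which may be differentiated term by term and begin as follows:*

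$$\begin{aligned}
e^{-iNz}\tau_1'&=N\tau_1-i(\partial_z\tau_1+\partial_x\tau_3)-\frac{3}{2N}\partial_x^2\tau_1+\frac{Q+iR}{N^2}+O(N^{-3}),\\
e^{-iNz}\sigma_1'&=N\sigma_1-i(\partial_z\sigma_1+\partial_x\sigma_3)-\frac{3}{2N}\partial_x^2\sigma_1+\frac{Q^*+iR^*}{N^2}+O(N^{-3}),\\
e^{-iNz}\tau_3'&=2N\tau_3-i(2\partial_z\tau_3+\partial_x\tau_1)+\frac{i}{2N}\tau_3^2+O(N^{-2}),\\
e^{-iNz}\sigma_3'&=2N\sigma_3-i(2\partial_z\sigma_3+\partial_x\sigma_1)+O(N^{-1}).
\end{aligned} \tag{3.3}$$

*Here $Q,R,Q^*,R^*$ are real. Moreover, $Q$ and $Q^*$ are quadratic in $(\tau,\sigma)$, with one derivative in each monomial, and*

$$\begin{aligned}
Q&\equiv\tfrac38\,\tau_1\partial_x\tau_1+\tfrac18\,\tau_1\partial_z\tau_3,\\
Q^*&\equiv-\tfrac34\,\tau_1\partial_x\sigma_1+\tfrac38\,\sigma_1\partial_x\tau_1-\tfrac18\,\sigma_1\partial_z\tau_3 .
\end{aligned} \tag{3.4}$$

*The sign $\equiv$ means equality up to monomials containing an undifferentiated factor $\tau_3$ or $\sigma_3$.*

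*Proof.* *Step 1. The half-space problem.* Consider the Stokes system in $y>0$ for the mode $e^{i(\kappa x+\xi z)}$, and put $K=(\kappa,\xi)^T$ and $k=|K|$. The decaying solution with tangential boundary value $b=(b_1,b_3)$ and no force has tangential and normal parts

$$\Big(b-y\frac{KK^T}{k}b\Big)e^{-ky},\qquad -iy\,(K\cdot b)\,e^{-ky}. \tag{3.5}$$

Green's formula with (3.5) gives the wall shear of the solution with boundary value $b$ and force $\boldsymbol f$:

$$-\Big(k+\frac{KK^T}{k}\Big)b+\int_0^\infty\Big[\Big(1-y\frac{KK^T}{k}\Big)\binom{f_1}{f_3}+iyKf_2\Big]e^{-ky}\,dy. \tag{3.6}$$

We apply these formulas to $e^{iNz}$ times a smooth amplitude. This means substituting $\kappa=-i\partial_x$ and $\xi=N-i\partial_z$, and expanding in $N^{-1}$ with $Y=Ny$ fixed.

Replace the coefficients of (3.2) by their Taylor series in $y=Y/N$. Since $\boldsymbol u$ and $\boldsymbol\phi$ vanish on the wall, the right-hand sides are smaller than the Laplacian by a factor $N^{-2}$. Iterating the half-space solution therefore gives a formal series. Each term is $e^{iNz-Y}$ times a polynomial in $Y$, whose coefficients are supported in $\operatorname{supp}a$. Truncating at high order and cutting off in $y$ yields the approximate solution. Its fluxes are $O(N^{-\infty})$ because of the oscillation in $z$.

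It remains to compute the first terms where $a=1$.

*Step 2. The viscous terms.* For $b=-h\tau$, the first term of (3.6) is $(k+KK^T/k)(h\tau)$, and

$$k+\frac{KK^T}{k}=\begin{pmatrix}\xi+\frac{3\kappa^2}{2\xi}&\kappa-\frac{\kappa^3}{2\xi^2}\\[2pt] \kappa-\frac{\kappa^3}{2\xi^2}&2\xi\end{pmatrix}+O(\xi^{-3}).$$

This gives all the linear terms displayed in (3.3). The contribution of order $N^{-2}$ is cubic in $(-i\partial_x,-i\partial_z)$ with real coefficients. It is thus purely imaginary and enters only $R$ and $R^*$.

*Step 3. The inertial terms.* By (3.5), $\boldsymbol u'=-e^{iNz-Y}\boldsymbol A$, where

$$\begin{aligned}
A_1&=\tau_1+iy(\partial_z\tau_1+\partial_x\tau_3)+O(N^{-2}),\\
A_2&=-iY\tau_3-y\big(\partial_x\tau_1+(1-Y)\partial_z\tau_3\big)+O(N^{-2}),\\
A_3&=(1-Y)\tau_3+O(N^{-1}).
\end{aligned}$$

The same holds for $\boldsymbol\phi'$ with $\sigma$ in place of $\tau$. Insert these expansions and (3.1) into $\boldsymbol f$ and $\boldsymbol g$, and omit the common factor $e^{iNz-Y}$. The terms of order one cancel in both $f_1$ and $g_1$. Up to $O(N^{-2})$,

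$$\begin{aligned}
f_1=y\Big\{&\big(1+\tfrac Y2\big)\tau_1\partial_x\tau_1+\big(\tfrac{3Y}2-1\big)\tau_1\partial_z\tau_3+2(1-Y)\tau_3\partial_z\tau_1\\
&-Y\tau_3\partial_x\tau_3+iY\big(\tfrac12\tau_1\partial_zp-\tau_3\partial_xp\big)\Big\},\\
g_1=-y\Big\{&4\tau_1\partial_x\sigma_1+\big(\tfrac Y2-1\big)\sigma_1\partial_x\tau_1+\big(\tfrac{3Y}2-1\big)\sigma_1\partial_z\tau_3+2(1-Y)\tau_3\partial_z\sigma_1\\
&+(2-3Y)\tau_3\partial_x\sigma_3+iY\big(\tfrac12\sigma_1\partial_zp-\tau_3\partial_x\varpi\big)\Big\}.
\end{aligned}$$

Up to $O(N^{-1})$, and in the case of $\boldsymbol g$ up to multiples of $\tau_3\sigma_3$,

$$f_2=Y^2\tau_3^2,\qquad f_3=-iY^2\tau_3^2,\qquad g_2=(Y-1)\tau_1\sigma_1,\qquad g_3=-iY\tau_1\sigma_1 .$$

By (3.6), the force $\boldsymbol f$ contributes

$$\int_0^\infty\big[f_1+y\,\partial_x(f_2+if_3)\big]e^{-2Y}dy+O(N^{-3})$$

to $e^{-iNz}\tau_1'$, and

$$\int_0^\infty\big[(1-Y)f_3+iYf_2\big]e^{-2Y}dy+O(N^{-2})$$

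to $e^{-iNz}\tau_3'$. The same formulas hold for $\boldsymbol g$ and $\sigma'$. Now use

$$\int_0^\infty Ye^{-2Y}dY=\int_0^\infty Y^2e^{-2Y}dY=\tfrac14,\qquad\int_0^\infty Y^3e^{-2Y}dY=\tfrac38 .$$

The contribution to $e^{-iNz}\tau_3'$ is $\frac{i}{N}(\frac34-\frac14)\tau_3^2$. The pressure terms in $f_1$ and $g_1$ are imaginary, and the real parts give

$$\begin{aligned}
4Q&\equiv\tfrac32\tau_1\partial_x\tau_1+\tfrac12\tau_1\partial_z\tau_3,\\
4Q^*&\equiv-4\tau_1\partial_x\sigma_1+\tfrac12\sigma_1\partial_x\tau_1-\tfrac12\sigma_1\partial_z\tau_3+\partial_x(\tau_1\sigma_1).
\end{aligned}$$

This is (3.4). Further iterations contribute only $O(N^{-3})$ to the wall shears. ∎

### 3.3. New null expressions from old ones

For a wall expression $P$, let $P'$ be its linearization in the direction $(\tau',\sigma')$. Substituting the expansions of Lemma 3.2 defines coefficients $e_m(P)$ by

$$e^{-iNz}P'\sim\sum_m e_m(P)N^{-m}.$$

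Let $P^\sharp$ be the linearization of $P$ in the direction $\tau'=(\partial_xp,\partial_zp)$, $\sigma'=(\partial_x\varpi,\partial_z\varpi)$.

**Lemma 3.3.** *If $P$ is null on $J$, then so are*

$$\operatorname{Re}e_{-1}(P),\qquad e_0(P)+P^\sharp,\qquad e_m(P)\quad(m\geq1).$$

*Proof.* Fix $s\in J$, $T\in\mathcal C_s$, and $J'\subset J$ as in Section 3.1. Write $P'[h]$ for the linearization of $P$ along the true shape derivatives.

If $h$ is real and constant near $s'\in J'$, then $T+t\boldsymbol V\in\mathcal C_{s'}$ for small $t$. By (3.1), near $s'$ one has $\dot\tau=\tau'+h(\partial_xp,\partial_zp)$, and similarly for $\dot\sigma$. Differentiating the identity $P=0$ gives

$$P'[h](s')+h(s')P^\sharp(s')=0. \tag{3.7}$$

The homogeneous problem (3.2) has a finite dimensional space of solutions. Evaluating $P'$ on them gives a space $\mathcal K$ of real functions on $J'$, of some dimension $r$. Take any distinct points $s_0,\dots,s_r\in J'$. Choose real numbers $c_0,\dots,c_r$, not all zero, such that $\sum_jc_j\zeta(s_j)=0$ for every $\zeta\in\mathcal K$. The real distribution

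$$\Lambda(h)=\sum_jc_j\big(P'[h](s_j)+h(s_j)P^\sharp(s_j)\big)$$

vanishes, by (3.7), on all $h$ that are locally constant near the points $s_j$. Hence it is a real linear combination of finitely many derivatives $h^{(l)}(s_j)$ with $l\geq1$.

Fix $j$ with $c_j\neq0$. Take $h=ae^{iNz}$, where $a=1$ near $s_j$ and $a=0$ near the other points. Then

$$e^{-iNs_j}\Lambda(h)=\sum_{l\geq1}\gamma_l(iN)^l$$

is a finite sum with real coefficients $\gamma_l$.

On the other hand, (3.2) is a Fredholm problem. The true shape derivative therefore differs from the approximate one of Lemma 3.2 by a homogeneous solution and an error of arbitrarily high order in $N^{-1}$. The homogeneous solution does not contribute to $\Lambda$. Thus

$$e^{-iNs_j}\Lambda(h)\sim c_j\Big(\sum_me_m(P)N^{-m}+P^\sharp\Big)(s_j).$$

Comparing the two formulas shows that the stated expressions vanish at $s_j$.

So they vanish at one point, at least, out of any $r+1$ points of $J'$. They are therefore nonzero at no more than $r$ points, and by continuity they vanish on $J'$. ∎

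We need two consequences of this lemma.

**Lemma 3.4.** *Let $P$ be a wall expression which is null on $J$ and homogeneous of degree $d$ in $(\tau,\sigma)$.*

*(i) Suppose that each monomial of $P$ contains at most one $z$-derivative. Let $P^\flat$ be obtained by writing $P$ in the variables*

$$\tau_1,\qquad\tau_3,\qquad\partial_z\tau_1,\qquad\partial_z\tau_3+\tfrac13\partial_x\tau_1,$$

*their analogues for $\sigma$, and their $x$-derivatives, and then keeping only the monomials that involve $\tau_1$, $\sigma_1$ and their $x$-derivatives alone. Then $P^\flat$ is null on $J$.*

*(ii) Suppose that $P$ involves only $\tau_1$, $\sigma_1$ and their $x$-derivatives. Expand it in Fourier coefficients as $P=\sum_\lambda P_\lambda$, where $P_\lambda$ collects the products whose $d$ indices satisfy $n_1^2+\dots+n_d^2=\lambda^2$. Then every $P_\lambda$ is null on $J$.*

*Proof.* (i) The map $\mathcal D:P\mapsto\operatorname{Re}e_{-1}(P)$ is a derivation commuting with $\partial_x$. By (3.3) and its $z$-derivative,

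$$\mathcal D\tau_1=\tau_1,\qquad\mathcal D\tau_3=2\tau_3,\qquad\mathcal D\partial_z\tau_1=2\partial_z\tau_1+\partial_x\tau_3,\qquad\mathcal D\partial_z\tau_3=4\partial_z\tau_3+\partial_x\tau_1,$$

and likewise for $\sigma$. The four variables in the statement are generalized eigenvectors of $\mathcal D$, with eigenvalues $1,2,2,4$.

The iterates $\mathcal D^kP$ span a finite dimensional space, and all of them are null by Lemma 3.3. On this space $P^\flat$ is the spectral component of $P$ for the eigenvalue $d$. It is therefore a linear combination of these iterates.

(ii) By (3.3), the map $P\mapsto\operatorname{Re}e_1(P)$ multiplies $P_\lambda$ by $3\lambda^2/(2L^2)$. Lemma 3.3 gives $\sum_\lambda\lambda^{2k}P_\lambda(T,s)=0$ for every $k\geq0$. The wall shears are analytic in $x$, so $P_\lambda(T,s)$ decays exponentially in $\lambda$. Now apply Lemma A.2. ∎

By (3.4), the reduction in (i) gives

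$$12\,Q^\flat=4\tau_1\partial_x\tau_1,\qquad12\,(Q^*)^\flat=-9\tau_1\partial_x\sigma_1+5\sigma_1\partial_x\tau_1 . \tag{3.8}$$

## 4. Uniqueness of the solutions

We now prove Proposition 2.1, and with it Theorem 1.1.

*Step 1. Choice of a boundary point.* Let $c$ be one of the countably many coefficients $\hat\tau_{j,n}$, $\hat\sigma_{j,n}$. The set

$$I_c=\{s\in I:\ c(T,s)\neq0\text{ for some }T\in\mathcal C_s\}$$

is open. By Baire's theorem there is a point $s_*\in I$ lying on the boundary of no $I_c$. From now on, *null* means null on some interval around $s_*$.

The following rule holds.

> If a finite product of these coefficients vanishes at $s_*$ for all $T\in\mathcal C_{s_*}$, then one of the factors is null.

Indeed, $\mathcal C_{s_*}$ is convex, and the coefficients are analytic on its finite dimensional simplices. So one factor $c$ vanishes on all of $\mathcal C_{s_*}$. Then $s_*$ lies neither in $I_c$ nor on its boundary.

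Next apply the statement on $e_0+P^\sharp$ in Lemma 3.3 to the cosine and sine coefficients of the wall shears, and separate real and imaginary parts. By (3.3), for every $n\in\mathbb Z$,

$$\begin{aligned}
\hat\tau_{1,n}\text{ null}\ &\Longrightarrow\ \widehat{(\partial_xp)}_n\text{ and }n\hat\tau_{3,n}\text{ null},\\
\hat\tau_{3,n}\text{ null}\ &\Longrightarrow\ \widehat{(\partial_zp)}_n\text{ and }n\hat\tau_{1,n}\text{ null}.
\end{aligned} \tag{4.1}$$

The same implications hold for $(\sigma,\varpi)$.

Finally, for $T=\mathrm{id}$ all these Fourier coefficients are analytic on $I$. A null coefficient therefore vanishes on the whole of $I$ when $T=\mathrm{id}$.

*Step 2. Every mode is present in the solution.* Let

$$S=\{n\in\mathbb Z:\ \hat\tau_{1,n}\text{ is not null}\}.$$

Since $\tau_1$ is real, $S=-S$. If $0\notin S$, then (4.1) gives $G=-\langle\partial_xp\rangle=0$ for $T=\mathrm{id}$. By (2.2) this forces $\boldsymbol u=0$, which is not primitive. Hence $0\in S$.

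Let $n\notin S$. Apply Lemma 3.3 with $\operatorname{Re}e_2$ to the real and imaginary parts of $\hat\tau_{1,n}$. Then $\hat Q_n$ is null. By Lemma 3.4(i) and (3.8), the $n$-th coefficient of $\tau_1\partial_x\tau_1$ is null. Since $n\ne0$, this says that

$$\sum_{j+k=n}\hat\tau_{1,j}\hat\tau_{1,k}\quad\text{is null}.$$

The numbers $j+k$ and $j^2+k^2$ determine the unordered pair $\{j,k\}$. By Lemma 3.4(ii), each product $\hat\tau_{1,j}\hat\tau_{1,k}$ is null. By Step 1, $j$ and $k$ cannot both belong to $S$. Thus $S$ is a subgroup of $\mathbb Z$.

Suppose that $S\neq\mathbb Z$. Then $S\subset d\mathbb Z$ for some $d\geq2$. Take $T=\mathrm{id}$. By (4.1), the functions $\tau_1,\tau_3,\partial_xp,\partial_zp$ on the flat wall contain only modes in $d\mathbb Z$. By unique continuation, $\boldsymbol u$ coincides with its translate by $2\pi L/d$. This contradicts primitivity. Hence

$$\hat\tau_{1,n}\text{ is not null for any }n\in\mathbb Z. \tag{4.2}$$

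We also have

$$\hat\tau_{3,0}\text{ is not null}. \tag{4.3}$$

Otherwise, Lemma 3.3 with $\operatorname{Im}e_1$ and (3.3) would show that $\langle\tau_3^2\rangle$ is null. Then $\hat\tau_{3,1}$ would be null, and so would $\hat\tau_{1,1}$ by (4.1), contrary to (4.2).

*Step 3. The axial adjoint shear vanishes.* Applying $\mathcal D$ to the expression in Lemma 3.1 shows that $2\langle\tau_1\sigma_1\rangle+4\langle\tau_3\sigma_3\rangle$ is null. Therefore

$$\langle\tau_1\sigma_1\rangle\quad\text{and}\quad\langle\tau_3\sigma_3\rangle\quad\text{are null}. \tag{4.4}$$

For $n\geq1$, let $\Pi_n$ be the projection onto the modes $\pm n$. By Lemma 3.4(ii), the expressions

$$\hat\tau_{1,0}\hat\sigma_{1,0}\qquad\text{and}\qquad P_n:=\langle\sigma_1\Pi_n\tau_1\rangle=2\operatorname{Re}\big(\hat\tau_{1,n}\overline{\hat\sigma_{1,n}}\big) \tag{4.5}$$

are null.

To obtain the imaginary parts we use the inertial terms. By Lemma 3.3,

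$$\operatorname{Re}e_2(P_n)=\langle Q\,\Pi_n\sigma_1\rangle+\langle Q^*\,\Pi_n\tau_1\rangle$$

is null. By Lemma 3.4(i) and (3.8), so is

$$4\big\langle(\Pi_n\sigma_1)\,\tau_1\partial_x\tau_1\big\rangle+\big\langle(\Pi_n\tau_1)\,(-9\tau_1\partial_x\sigma_1+5\sigma_1\partial_x\tau_1)\big\rangle .$$

Apply Lemma 3.4(ii) with $\lambda^2=2n^2$. In each product, one index is $\pm n$ and the other two add up to $\mp n$. The condition $\lambda^2=2n^2$ holds exactly when one of these two is zero. We obtain the null expression

$$4\hat\tau_{1,0}\langle(\Pi_n\sigma_1)\partial_x\tau_1\rangle-9\hat\tau_{1,0}\langle(\Pi_n\tau_1)\partial_x\sigma_1\rangle+5\hat\sigma_{1,0}\langle(\Pi_n\tau_1)\partial_x\tau_1\rangle .$$

The last average is zero. After an integration by parts, the expression equals

$$13\,\hat\tau_{1,0}\,\langle(\Pi_n\sigma_1)\partial_x\tau_1\rangle=-\frac{26n}{L}\,\hat\tau_{1,0}\operatorname{Im}\big(\hat\tau_{1,n}\overline{\hat\sigma_{1,n}}\big).$$

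Together with (4.5), this shows that $\hat\tau_{1,0}\hat\tau_{1,n}\hat\sigma_{1,-n}$ is null. By (4.2), (4.5) and Step 1, $\hat\sigma_{1,n}$ is null for every $n\in\mathbb Z$.

*Step 4. Conclusion.* By (4.1) for $\sigma$, the coefficient $\hat\sigma_{3,n}$ is null for every $n\neq0$. Hence (4.4) gives $\hat\tau_{3,0}\hat\sigma_{3,0}=0$ at $s_*$ for all $T\in\mathcal C_{s_*}$. By (4.3) and Step 1, $\hat\sigma_{3,0}$ is null as well. Using (4.1) once more, all Fourier coefficients of $\partial_x\varpi$ and $\partial_z\varpi$ are null.

For $T=\mathrm{id}$ we conclude that

$$\sigma_1=\sigma_3=\partial_x\varpi=\partial_z\varpi=0$$

on the flat part of the wall. Unique continuation gives $\boldsymbol\phi=0$. Then (2.1) gives $\nabla\varpi=0$, so that $Z^*=0$. This contradiction proves Proposition 2.1. ∎

## 5. Structural stability

This section contains the proof of Theorem 1.2. Call $T\in\mathcal E^\infty$ *nondegenerate* if $D_Z\mathcal F$ is invertible at the Poiseuille flow. Let $\mathcal U$ be the set of nondegenerate $T$ for which the Poiseuille flow is the only solution with $\boldsymbol F=0$.

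*Step 1. Density.* Nondegeneracy is an open condition. To see that it is dense, replace $T$ by $\lambda T$ with $\lambda>0$, keeping $L$ and $\Phi$ fixed. Then $\|\nabla U\|_{L^\infty}\le C\lambda^{-3}$, while the Poincaré constant of the cross-section is at most $C\lambda$. An element $\boldsymbol w$ of the kernel of the linearization therefore satisfies

$$\|\nabla\boldsymbol w\|_{L^2}^2=-\int_\Omega w_1\,\boldsymbol w\cdot\nabla U\le C\lambda^{-1}\|\nabla\boldsymbol w\|_{L^2}^2 .$$

So $\lambda T$ is nondegenerate for large $\lambda$. By the analytic Fredholm theorem, it is nondegenerate for all $\lambda>0$ outside a discrete set. Theorem 1.1(a) and Baire's theorem now show that $\mathcal U$ is dense.

*Step 2. A priori bound.* We use Hopf's construction of a flux carrier. Let

$$a=c\,\min\{1,\operatorname{dist}(\cdot,\partial\Sigma)/\delta\},$$

with $c$ chosen so that $\int_\Sigma a=\Phi$. For a solution of (1.1)–(1.2), the field $\boldsymbol w=\boldsymbol u-a\boldsymbol e_1$ has zero flux, and

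$$\|\nabla\boldsymbol w\|_{L^2}^2=-\int_\Omega\nabla a\cdot\nabla w_1-\int_\Omega w_1\,\boldsymbol w\cdot\nabla a+\int_\Omega\boldsymbol F\cdot\boldsymbol w .$$

By Poincaré's inequality in the layer of width $\delta$, the second integral is at most $C|\Phi|\delta\|\nabla\boldsymbol w\|_{L^2}^2$ in absolute value. Choosing $\delta$ small bounds $\boldsymbol u$ in $H^1$. The bound is uniform for $T$ near a given element of $\mathcal E^\infty$ and for $\|\boldsymbol F\|_{L^2}\le1$.

*Step 3. Openness and uniqueness.* Let $T\in\mathcal U$. By the implicit function theorem, for $(T',\boldsymbol F)$ near $(T,0)$ there is exactly one solution in a fixed $X$-neighbourhood of the Poiseuille flow for $T$.

Now let $(T_j,\boldsymbol F_j)\to(T,0)$, and let $Z_j$ be any corresponding solutions. By Step 2, a subsequence of the velocities converges weakly in $H^1$ and strongly in $L^4$. The nonlinear terms then converge in $H^{-1}$. The Stokes isomorphism shows that this subsequence of $Z_j$ converges strongly in $X$. The limit solves the unforced problem for $T$, so it is the Poiseuille flow.

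Consequently, for $(T',\boldsymbol F)$ close enough to $(T,0)$, every solution lies in the neighbourhood above. This proves that $\mathcal U$ is open and that the solution is unique for small $\boldsymbol F$.

The implicit function theorem also gives $\|\boldsymbol u-\boldsymbol U\|_{H^1}\le C\|\boldsymbol F\|_{L^2}$. The $H^2$ estimate follows from the regularity theory for the Stokes system [8]. ∎

## Appendix A. Two elementary lemmas

The first lemma replaces the Sard–Smale theorem. Analyticity provides a local family of solutions without any transversality assumption.

**Lemma A.1.** *Let $\mathcal X,\mathcal Y,\mathcal P$ be Banach spaces, with $\mathcal X$ and $\mathcal P$ separable. Let $\mathcal G:\mathcal O\to\mathcal Y$ be real analytic on an open set $\mathcal O\subset\mathcal X\times\mathcal P$, and suppose that its derivative in the first variable is Fredholm. Then at least one of the following holds.*

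*(i) The projection of $\mathcal G^{-1}(0)$ to $\mathcal P$ is thin.*

*(ii) There is an analytic map $\zeta$ on a ball of $\mathcal P$ with $(\zeta(t),t)\in\mathcal O$ and $\mathcal G(\zeta(t),t)=0$.*

*Proof.* The zero set is covered by countably many neighbourhoods in which the Lyapunov–Schmidt reduction applies. We may therefore assume that $\mathcal X=\mathbb R^d$, that $\mathcal Y$ is finite dimensional, and that $\mathcal O$ is a product of balls. We argue by induction on $d$.

If $\mathcal G\equiv0$, then (ii) holds. Otherwise let $g\not\equiv0$ be a component of $\mathcal G$. For $d=0$, this gives (i).

For $d\geq1$, choose $\xi_0$ with $g(\xi_0,\cdot)\not\equiv0$. The set $\{t:g(\xi_0,t)=0\}$ is thin. Let $(\xi,t)$ be a zero of $\mathcal G$ with $t$ outside this set. Then $g(\cdot,t)$ vanishes to finite order at $\xi$. Hence some derivative $\partial_\xi^\alpha g$ vanishes at $(\xi,t)$ and has nonzero gradient in $\xi$ there.

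By the implicit function theorem and separability, all such zeros lie on countably many analytic graphs, each expressing one coordinate of $\xi$ in terms of the others and of $t$. The induction hypothesis applies to the restriction of $\mathcal G$ to each graph. If (ii) holds for one of them, it holds for $\mathcal G$. Otherwise (i) holds. ∎

**Lemma A.2.** *Let $\lambda_j\geq0$ be distinct, and suppose that $\sum_j|c_j|e^{\epsilon\lambda_j}<\infty$ for some $\epsilon>0$. If $\sum_jc_j\lambda_j^{2k}=0$ for all integers $k\geq0$, then every $c_j$ is zero.*

*Proof.* The function $H(t)=\sum_jc_j\cos(\lambda_jt)$ is holomorphic for $|\operatorname{Im}t|<\epsilon$, and all its derivatives vanish at $0$. Hence $H\equiv0$. The mean value of $H(t)\cos(\lambda_jt)$ over the real line is a nonzero multiple of $c_j$. ∎

## References

[1] S. Agmon, A. Douglis and L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II, *Comm. Pure Appl. Math.* 17 (1964).

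[2] C. J. Amick, Steady solutions of the Navier–Stokes equations in unbounded channels and pipes, *Ann. Scuola Norm. Sup. Pisa Cl. Sci.* (4) 4 (1977).

[3] J. Bang, C. Gui, Y. Wang and C. Xie, Liouville-type theorems for steady solutions to the Navier–Stokes system in a slab, *J. Fluid Mech.* (2025). (The corresponding question in a slab, under a smallness condition on the velocity.)

[4] R. Czaja and C. Rocha, Transversality in scalar reaction–diffusion equations on a circle, *J. Differential Equations* 245 (2008).

[5] E. N. Dancer, Perturbation of zeros in the presence of symmetries, *J. Austral. Math. Soc. Ser. A* 36 (1984).

[6] H. Faisst and B. Eckhardt, Traveling waves in pipe flow, *Phys. Rev. Lett.* 91 (2003).

[7] C. Foias and R. Temam, Structure of the set of stationary solutions of the Navier–Stokes equations, *Comm. Pure Appl. Math.* 30 (1977).

[8] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations: Steady-State Problems*, 2nd ed., Springer, 2011.

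[9] G. P. Galdi, F. Gazzola, M. V. Korobkov, X. Ren and G. Sperone, On the uniqueness and structural stability of Couette–Poiseuille flow in a channel for arbitrary values of the flux, arXiv:2602.16460.

[10] D. Henry, *Perturbation of the Boundary in Boundary-Value Problems of Partial Differential Equations*, Cambridge University Press, 2005.

[11] R. Joly and G. Raugel, Generic hyperbolicity of equilibria and periodic orbits of the parabolic equation on the circle, *Trans. Amer. Math. Soc.* 362 (2010).

[12] O. A. Ladyzhenskaya and V. A. Solonnikov, Determination of solutions of boundary value problems for stationary Stokes and Navier–Stokes equations having an unbounded Dirichlet integral, *Zap. Nauchn. Sem. LOMI* 96 (1980).

[13] C. B. Morrey, *Multiple Integrals in the Calculus of Variations*, Springer, 1966.

[14] P. J. Rabier, Invertibility of the Poiseuille linearization for stationary two-dimensional channel flows: symmetric case; nonsymmetric case, *J. Math. Fluid Mech.* 4 (2002).

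[15] J.-C. Saut and R. Temam, Generic properties of nonlinear boundary value problems, *Comm. Partial Differential Equations* 4 (1979).

[16] K. Sha, Y. Wang and C. Xie, Uniform structural stability and uniqueness of Poiseuille flows in a two dimensional periodic strip, arXiv:2011.07467.

[17] K. Sha, Y. Wang and C. Xie, Uniqueness and uniform structural stability of Poiseuille flows with large fluxes in two-dimensional strips, arXiv:2305.14853.

[18] K. Sha, Y. Wang and C. Xie, Rigidity of Hagen–Poiseuille flows in a straight pipe, arXiv:2612.01767.

[19] Y. Wang and C. Xie, Uniform structural stability of Hagen–Poiseuille flows in a pipe, arXiv:1911.11907.

[20] H. Wedin and R. R. Kerswell, Exact coherent structures in pipe flow: travelling wave solutions, *J. Fluid Mech.* 508 (2004).
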